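\documentclass{amsart}
\usepackage{amssymb,amscd}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\pc}[1]{#1^{\wedge}_{p}}
\newcommand{\wh}{\widehat}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Map}{Map}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\makeatletter
\let\c@equation\c@thm
\makeatother

\begin{document}

\title{Borel Constructions and Equivariant Homotopy Type}
\author{Claude}
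\date{Autonomous unpublished manuscript}

\begin{abstract}
When a torus acts on a finite complex with nilpotent fixed set, the fixed
set is a retract of the homotopy fixed set, without any completion, and the
Borel construction determines its homotopy type. If the stabilizers are
connected and all subtori have nilpotent fixed sets, the Borel construction
determines the equivariant homotopy type.
\end{abstract}

\maketitle

\section*{Introduction}

An action of a compact Lie group $G$ on a space $X$ is visible to ordinary
homotopy theory through the Borel fibration $X_{hG}=EG\times_{G}X\to BG$. A
basic problem of transformation groups is to recover the action, and above
all its fixed set, from this fibration. For a torus $T$ acting on a finite
complex, the localization theorem \cite{Hsiang} recovers the rational
cohomology of $X^{T}$ with its grading reduced modulo two. Sullivan
\cite{SuGT} proposed recovering the fixed set itself from the space $X^{hG}$
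of sections. His conjecture, proved by Miller \cite{Miller} for trivial
actions and by Carlsson \cite{Carlsson}, Lannes \cite{Lannes}, and Dwyer,
Miller, and Neisendorfer \cite{DMN} in general, gives the $p$-completion of
$X^{G}$ when $G$ is a finite $p$-group. Dwyer and Wilkerson \cite{DW} found a
cohomological form of it, and Notbohm \cite{Notbohm} extended it to tori.
Recently Burklund and Subramanian \cite{BS} gave a formula for the mod $p$
cochains of $X^{C_{p}}$ as an $E_{\infty}$ algebra.

These results leave the integral problem open. For a torus they apply at
every prime, but the $p$-completions of a finite complex do not determine its
homotopy type \cite{HR}. The usual remedy is to add a rational theorem, and
here the rational statement is false. The rotation of $S^{3}$ that fixes a
circle has a rationally trivial Borel fibration, so rationally it cannot be
told from the trivial action. Buijs, F\'elix, Huerta, and Murillo \cite{BFHM}
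show that the passage from fixed points to rational homotopy fixed points of
a torus is injective on rational homotopy groups, and that it is often far
from an equivalence.

We show that the integral problem nevertheless has a positive solution.

\begin{main}
Let $T$ be a torus, and let $X$ and $Y$ be finite $T$-complexes with
connected stabilizers. Suppose that $X^{H}$ and $Y^{H}$ are nilpotent for
every subtorus $H$. Then $X$ and $Y$ are $T$-homotopy equivalent if and only
if $X_{hT}$ and $Y_{hT}$ are fiber homotopy equivalent over $BT$.
\end{main}

A finite $T$-complex is a $T$-CW complex with finitely many equivariant
cells; compact smooth $T$-manifolds are examples \cite{Illman}. We call a
space nilpotent when each of its components is, so fixed sets may be
disconnected or empty. The theorem applies, for instance, to every semifree
circle action on a simply connected closed manifold whose fixed components
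are simply connected. If $X$ and $Y$ are also $2$-connected, then the maps to
$BT$ are second Postnikov sections, and so the homotopy type of the space
$X_{hT}$ alone determines the equivariant homotopy type up to an automorphism
of $T$.

The key step is an integral form of Sullivan's conjecture, which needs no
hypothesis on the stabilizers. A \emph{Borel map} from $X$ to $Y$ is a map
$X_{hT}\to Y_{hT}$ over $BT$, and a \emph{Borel equivalence} is a Borel map
that is an equivalence. We write $[X,Y]_{hT}$ for the set of fiber homotopy
classes of Borel maps.

\begin{theorem}\label{thmA}
Let $Y$ be a finite $T$-complex with $Y^{T}$ nilpotent. Then the inclusion
$Y^{T}\to Y^{hT}$ has a left homotopy inverse. For finite $T$-complexes with
nilpotent fixed sets, there are functions
\[
\epsilon\colon [X,Y]_{hT}\longrightarrow [X^{T},Y^{T}]
\]
that preserve composition and send each equivariant map to its restriction.
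\end{theorem}

In particular, for such complexes:
\begin{enumerate}
\item If $X$ and $Y$ are Borel equivalent, then $X^{T}$ and $Y^{T}$ are
homotopy equivalent.
\item If two equivariant maps are homotopic as Borel maps, then their
restrictions to the fixed sets are homotopic.
\end{enumerate}
A retraction is the most that can be asked for. For the trivial action of the
circle on $S^{3}$, the homotopy fixed set $\Map(\mathbb{C}P^{\infty},S^{3})$
has uncountably many components \cite{Gray}. For the same reason, a Borel map
need not come from an equivariant map.

Tori are the only groups for which the problem has such a solution.

\begin{theorem}\label{thmB}
If a compact Lie group $G$ is not a torus, then there is a finite $G$-complex
that is Borel equivalent to a point and whose fixed set is simply connected
and not contractible.
\end{theorem}

This is an easy example of the kind studied by Jones \cite{Jones} and Oliver
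\cite{Oliver}, and we include it to complete the picture. We also show that
the Main Theorem fails if either the nilpotence or the connectedness
hypothesis is dropped.

\medskip

The proofs use two earlier techniques. From Mandell \cite{Mandell} we take
the description of the arithmetic square by mapping spaces of $E_{\infty}$
algebras, and the method of retracting one such square onto another. The
principle that unipotent automorphisms create no new homotopy types with
given completions goes back to Sullivan \cite{SuInf} and Wilkerson
\cite{Wilkerson}. We prove the version for diagrams that we need.

\section{Outline of the Argument}\label{secoutline}

This section states four results and deduces Theorem~\ref{thmA} and the Main
Theorem from them. We use the language of $\infty$-categories, so that all
limits, fibers, and mapping spaces are homotopy invariant. The Borel maps
from $X$ to $Y$ are then the maps between the corresponding functors from
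$BT$ to spaces. We use without comment that restricting a finite $T$-complex
to a closed subgroup $H$ gives a finite $H$-complex, up to $H$-homotopy
equivalence \cite{IllmanRes}.

Write $\pc{W}$ for the Bousfield--Kan $p$-completion of $W$, and put
$\wh{W}=\prod_{p}\pc{W}$. We need the following standard facts
\cite{BK,Bousfield,MP}. The space $\pc{W}$ is always $H\Fp$-local, and it is
the $H\Fp$-localization of $W$ when $W$ is nilpotent. Completion preserves
nilpotent fibrations with connected fiber. If $W$ is connected, nilpotent,
and of finite type, then $W\to\wh{W}$ is profinite completion on homotopy
groups; we call any map equivalent to this one a \emph{completion}. On
finitely generated nilpotent groups, profinite completion is exact, each
group embeds in its completion, and in the completion all subgroups of finite
index are open and commutator subgroups of closed normal subgroups are closed.

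The $p$-adic input is Sullivan's conjecture for tori
(compare \cite{Notbohm}).

\begin{prop}\label{padic}
For every finite $T$-complex $Y$ and every prime $p$, the natural map
$\sigma\colon \pc{(Y^{T})}\to(\pc{Y})^{hT}$ is an equivalence.
\end{prop}

Thus a Borel map $f$ from $X$ to $Y$ determines maps
\begin{equation}\label{deffp}
f_{p}=\sigma^{-1}\circ(\pc{f})^{hT}\circ\sigma\colon
\pc{(X^{T})}\longrightarrow\pc{(Y^{T})}.
\end{equation}
We have to show that they are the completions of a single map.

Let $C^{*}W$ be the $E_{\infty}$ algebra of integral cochains on $W$. For an
$E_{\infty}$ $\Z$-algebra $R$, possibly nonconnective, put
\[
W(R)=\Map_{E_{\infty}}(C^{*}W,R).
\]
This functor of $R$ preserves limits, and evaluation gives a natural map
$W\to W(R)$. Since $\Map(V,W(\Z_{p}))=W(C^{*}(V;\Z_{p}))$, the space
$W(\Z_{p})$ is $H\Fp$-local. So for nilpotent $W$, evaluation extends
naturally to a map $\wh{W}\to\prod_{p}W(\Z_{p})=W(\Zhat)$. With
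$\A=\Zhat\otimes\Q$, we obtain a commutative square
\begin{equation}\label{square}
\begin{CD}
W@>>>\wh{W}\\
@VVV @VVV\\
W(\Q)@>>>W(\A)
\end{CD}
\end{equation}
that is natural in the nilpotent space $W$.

\begin{prop}\label{arith}
The square \eqref{square} is a pullback when $W$ is a nilpotent finite
complex.
\end{prop}

These two propositions are proved in Section~\ref{secprelim}. In
Section~\ref{secretract} we combine them to prove the following theorem.

\begin{thm}\label{retract}
Let $Y$ be a finite $T$-complex with $F=Y^{T}$ nilpotent, and let
$i\colon F\to Y^{hT}$ be the inclusion. There is a map $r\colon Y^{hT}\to F$
such that $r\circ i$ is homotopic to the identity and, for every $p$, the
composite
\[
Y^{hT}\xrightarrow{\ r\ }F\longrightarrow\pc{F}
\xrightarrow{\ \sigma\ }(\pc{Y})^{hT}
\]
is homotopic to the map induced by $Y\to\pc{Y}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thmA}]
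Put $\epsilon(f)=r\circ f^{hT}\circ i$. If $f$ is equivariant, then
$f^{hT}\circ i=i\circ f^{T}$, so $\epsilon(f)=f^{T}$. In general, the last
assertion of Theorem~\ref{retract} shows that $\pc{\epsilon(f)}$ and $f_{p}$
agree on $X^{T}$. As $X^{T}$ is nilpotent, this gives
\begin{equation}\label{epsp}
\pc{\epsilon(f)}\simeq f_{p}\qquad\text{for every }p.
\end{equation}
The maps $f_{p}$ preserve composition. Two maps from a finite complex to a
nilpotent space of finite type are homotopic if they become homotopic after
completion \cite[\S3]{SuGen}. Hence $\epsilon$ preserves composition.
\end{proof}

For the Main Theorem we apply Theorem~\ref{thmA} to each subtorus. This gives
equivalences between the fixed sets one at a time, while
Proposition~\ref{padic} gives a coherent equivalence between their
completions. The next theorem, proved in Sections~\ref{sectowers}
and~\ref{secmoduli}, says that these data suffice. In it, completions and the
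Postnikov sections $P_{n}$ of diagrams are formed objectwise.

\begin{thm}\label{descent}
Let $\cC$ be an $\infty$-category with finitely many objects and with mapping
spaces of finite type. Let $X$ and $Y$ be $\cC$-diagrams of connected
nilpotent spaces of finite type. Suppose that there is an equivalence of
diagrams $g\colon\wh{X}\to\wh{Y}$ such that each $g(c)$ is homotopic to the
completion of an equivalence $X(c)\to Y(c)$. Then the diagrams $P_{n}X$ and
$P_{n}Y$ are equivalent for every $n$.
\end{thm}

\begin{proof}[Proof of the Main Theorem]
One direction is clear. For the other, let $f$ be a Borel equivalence from
$X$ to $Y$. Let $\cO$ be the full topological subcategory of $T$-spaces on
the orbits $T/H$ that occur in $X$ or $Y$. It has finitely many objects, each
$H$ is a subtorus, and each mapping space is empty or a torus. The functor
that sends a $T$-space $X$ to the diagram $X^{\bullet}\colon T/H\mapsto X^{H}$
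identifies the homotopy theory of $T$-CW complexes having these orbits with
that of $\cO^{\mathrm{op}}$-diagrams of spaces \cite{Elmendorf,DK}.

There is a map of diagrams from $X^{\bullet}$ to the diagram
$T/H\mapsto(\pc{X})^{hH}$ of Borel maps from $T/H$ to $\pc{X}$. The values of
the target are $H\Fp$-local and those of the source are nilpotent, so the map
extends to $\pc{(X^{\bullet})}$. The extension is an equivalence, by
Proposition~\ref{padic} for the tori $H$. The same holds for $Y$, and so $f$
induces equivalences of diagrams
\[
g_{p}\colon\pc{(X^{\bullet})}\longrightarrow\pc{(Y^{\bullet})}.
\]
By Theorem~\ref{thmA} and \eqref{epsp} for $H$, there is an equivalence
$X^{H}\to Y^{H}$ whose $p$-completion is $g_{p}(T/H)$ for every $p$. In
particular all the $g_{p}$ induce the same isomorphism
$\pi_{0}X^{\bullet}\cong\pi_{0}Y^{\bullet}$.

Let $\cC$ be the category of elements of this diagram of finite sets. Its
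objects are the pairs consisting of an orbit $T/H$ in $\cO$ and a component
of $X^{H}$, and its mapping spaces are again empty or tori. We may regard
$X^{\bullet}$ and $Y^{\bullet}$ as $\cC$-diagrams of connected spaces, and
then $g=\prod_{p}g_{p}$ satisfies the hypothesis of Theorem~\ref{descent}.
Therefore $P_{n}X^{\bullet}\simeq P_{n}Y^{\bullet}$ for every $n$.

Take $n$ larger than the dimensions of the spaces $X$ and $Y$. By induction
over the equivariant cells of $X$, the map
$X^{\bullet}\to P_{n}X^{\bullet}\simeq P_{n}Y^{\bullet}$ lifts to a $T$-map
$h\colon X\to Y$. For $T/H$ in $\cO$, the map $h^{H}$ is an equivalence on
$n$-th Postnikov sections. It is therefore a homology isomorphism in degrees
at most $n$, and hence in all degrees. A homology isomorphism of nilpotent
spaces is an equivalence, so $h$ is a $T$-homotopy equivalence.
\end{proof}

\section{The Proof of Propositions~\ref{padic} and~\ref{arith}}
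\label{secprelim}

Both propositions follow quickly from published theorems. For the first we
use Sullivan's conjecture in this form \cite{Carlsson,Lannes,DMN}: if $\pi$
is a finite $p$-group and $Y$ is a finite $\pi$-complex, then
$\pc{(Y^{\pi})}\to(\pc{Y})^{h\pi}$ is an equivalence.

\begin{proof}[Proof of Proposition~\ref{padic}]
Let $T_{m}$ be the subgroup of elements of order dividing $p^{m}$, and let
$T_{\infty}$ be the union of the $T_{m}$, with the discrete topology. The
fiber of $BT_{\infty}\to BT$ is a product of copies of $K(\Z[1/p],1)$, which
is $\Fp$-acyclic. Since $\pc{Y}$ is $H\Fp$-local, it follows that
\[
(\pc{Y})^{hT}\simeq(\pc{Y})^{hT_{\infty}}\simeq\lim_{m}\,(\pc{Y})^{hT_{m}}.
\]
The subgroup $T_{\infty}$ is dense in $T$, and $Y$ has finitely many
stabilizers, so $Y^{T_{m}}=Y^{T}$ for large $m$. For these $m$ the map
$\pc{(Y^{T})}\to(\pc{Y})^{hT_{m}}$ is an equivalence, and we pass to the
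limit.
\end{proof}

For the second we use the following result of Mandell \cite[\S1]{Mandell}: if
$W$ is connected, nilpotent, and of finite type, then both vertical maps in
\eqref{square} are rationalizations.

\begin{proof}[Proof of Proposition~\ref{arith}]
For connected $W$, this result identifies \eqref{square} with the arithmetic
square of $W$, which is a pullback \cite{DDK}. In general let $W_{c}$ be the
components of $W$. Then $C^{*}W=\prod_{c}C^{*}W_{c}$. So for an ordinary ring
$R$, the space $W(R)$ is the disjoint union of the spaces
$\prod_{c}W_{c}(e_{c}R)$ over all decompositions $1=\sum_{c}e_{c}$ into
orthogonal idempotents. For $R=\Q$, one $e_{c}$ must equal $1$. A point
$(w_{p})$ of $\wh{W}$ gives the decomposition of $1\in\Zhat\subset\A$ in
which $e_{c}$ is supported on the primes with $w_{p}\in\pc{(W_{c})}$. Thus
$e_{c}=1$ exactly on $\wh{W_{c}}$, and the pullback is the disjoint union of
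the pullbacks for the components.
\end{proof}

\section{The Proof of Theorem~\ref{retract}}\label{secretract}

We map $Y^{hT}$ to a pullback that depends only on $F$. This pullback is the
arithmetic square of $F$ with larger rings in its bottom row, and a lemma
about those rings retracts it onto $F$. We may assume that $T$ is nontrivial
and that $Y$ is nonempty.

First we reduce to the case of simply connected $Y$. Attaching finitely many
free cells $T\times D^{1}$ and then $T\times D^{2}$, we embed $Y$ in a simply
connected finite $T$-complex $Y'$ with the same fixed set. By
Proposition~\ref{padic}, the map $(\pc{Y})^{hT}\to(\pc{(Y')})^{hT}$ is an
equivalence. So a map $r$ with the required properties for $Y'$ restricts to
one for $Y$. From now on $Y$ is simply connected.

Let $S$ be the multiplicative subset of $H^{*}(BT;\Q)$ generated by the
nonzero classes of degree two. For an $E_{\infty}$ $\Z$-algebra $R$ with an
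action of $T$, put
\[
\tau R=S^{-1}(R\otimes\Q)^{hT}.
\]
This is an $E_{\infty}$ algebra over $K=\tau\Q$. As $H^{*}(BT;\Q)$ is a
polynomial ring, we can identify $K$ with the graded ring
$S^{-1}H^{*}(BT;\Q)$, with zero differential. As $BT$ has finite type, the
trivial actions on $\A$ and $C^{*}F$ give
\[
\tau\A\simeq K\otimes\A,\qquad \tau C^{*}F\simeq K\otimes C^{*}F.
\]
We have $\tau C^{*}Y=S^{-1}C^{*}(Y_{hT};\Q)$. This vanishes when $Y$ is
replaced by an orbit $T/H$ with $H\neq T$, because some element of $S$
restricts to zero on $BH$. Induction over the cells of $Y$ outside $F$ gives
the localization theorem: restriction is an equivalence
\begin{equation}\label{localization}
\tau C^{*}Y\xrightarrow{\ \simeq\ }\tau C^{*}F.
\end{equation}

For $R=\Q$ or $\A$, let $Y^{\tau}(R)$ be the space of $K$-algebra maps from
$\tau C^{*}Y$ to $\tau R$. The space $Y(R)^{hT}$ is the space of equivariant
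$E_{\infty}$ maps from $C^{*}Y$ to $R$. So applying $\tau$ gives a map
\[
Y(R)^{hT}\longrightarrow Y^{\tau}(R),
\]
natural in $Y$ and $R$. For the trivial action on $F$ we have
$F^{\tau}(R)=F(K\otimes R)$, and the composite
$F(R)\to F(R)^{hT}\to F^{\tau}(R)$ is induced by the unit $R\to K\otimes R$.

The square \eqref{square} for $Y$ is equivariant, by naturality. Taking
homotopy fixed points and applying $\tau$, we obtain a map from $Y^{hT}$ to
the pullback $P_{Y}$ of the bottom row of the following commutative diagram.
\begin{equation}\label{rows}
\begin{CD}
\wh{F}@>>>F(\A)@<<<F(\Q)\\
@| @VVV @VVV\\
\wh{F}@>>>F(K\otimes\A)@<<<F(K)\\
@VVV @VVV @VVV\\
\wh{Y}^{hT}@>>>Y^{\tau}(\A)@<<<Y^{\tau}(\Q)
\end{CD}
\end{equation}
The lower vertical maps are induced by the inclusion of $F$ in $Y$. They are
equivalences, by Proposition~\ref{padic} and \eqref{localization}. The
pullback of the top row is $F$, by Proposition~\ref{arith}. Write $P$ for the
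pullback of the middle row, and $j\colon F\to P$ for the induced map. By
naturality for the inclusion of $F$ in $Y$, the composite
\begin{equation}\label{toP}
F\xrightarrow{\ i\ }Y^{hT}\longrightarrow P_{Y}\simeq P
\end{equation}
is homotopic to $j$.

It remains to retract $P$ onto $F$. There is no map of algebras from $K$ to
$\Q$, so this cannot be done one corner at a time. We use instead the
pullback
\[
B=\A\times_{K\otimes\A}K
\]
of $E_{\infty}$ $\Q$-algebras.

\begin{lem}\label{augment}
The projection $B\to\A$ factors as $B\to\Q\to\A$.
\end{lem}

\begin{proof}
We model $E_{\infty}$ $\Q$-algebras by unbounded commutative differential
graded algebras. Then $B$ is modeled by the algebra of polynomial forms
\[
\{\omega\in K\otimes\A\otimes\Q[s,ds]\ :\ \omega(0)\in\A,\ \omega(1)\in K\},
\]
and the projection to $\A$ is evaluation at $s=0$. Since $K$ lies in even
degrees, the even part $B^{\mathrm{ev}}$ consists of functions of $s$, and
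the odd part $B^{\mathrm{odd}}$ consists of all multiples of $ds$. The even
cocycles are the constants in $\A\cap K=\Q$, and every odd element is a
cocycle. Choose a graded $\Q$-linear complement $C$ to $dB^{\mathrm{ev}}$ in
$B^{\mathrm{odd}}$. We have $dC=0$ and $C\cdot C=0$. Thus $\Q\oplus C$ is a
differential graded subalgebra, and its inclusion is a quasi-isomorphism.
Evaluation at $s=0$ vanishes on $C$, so on this subalgebra it factors through
$\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{retract}]
Since $F(-)$ preserves pullbacks, we have
\[
P\simeq\wh{F}\times_{F(\A)}\bigl(F(\A)\times_{F(K\otimes\A)}F(K)\bigr)
\simeq\wh{F}\times_{F(\A)}F(B).
\]
In these terms $j$ is induced by the unit $\Q\to B$, regarded as a map of
algebras over $\A$. The map $B\to\Q$ of Lemma~\ref{augment} is also a map
over $\A$, so it induces a map
\[
q\colon P\longrightarrow\wh{F}\times_{F(\A)}F(\Q)\simeq F
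\]
over $\wh{F}$. The composite $\Q\to B\to\Q$ is homotopic to the identity over
$\A$, because $\Q$ is initial among $\Q$-algebras over $\A$. Hence $q\circ j$
is homotopic to the identity.

Let $r$ be the composite of $Y^{hT}\to P_{Y}\simeq P$ with $q$. By
\eqref{toP}, the map $r\circ i$ is homotopic to the identity. Since $q$ is a
map over $\wh{F}$, the composite of $r$ with $F\to\wh{F}$ is
$Y^{hT}\to\wh{Y}^{hT}\simeq\wh{F}$. Projecting to the factor at $p$ gives the
last assertion.
\end{proof}

\section{A Reduction of Theorem~\ref{descent}}\label{sectowers}

Here we translate Theorem~\ref{descent} into a statement about spaces of
towers. We need the principal refinement of the Postnikov tower in a form
that is functorial and uses no base points, so we recall its construction.

Let $u\colon W\to V$ be a map of connected nilpotent spaces whose fiber
$\Phi$ is $(n-1)$-connected, with $n\geq1$. The group $\pi_{1}W$ acts
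nilpotently on $\pi_{n}\Phi$. Write
$\pi_{n}\Phi=\Gamma^{1}\supset\Gamma^{2}\supset\cdots$ for the lower central
series of this action. By the relative Hurewicz theorem, the reduced homology
of the cofiber of $u$ vanishes in degrees at most $n$, and in degree $n+1$ it
is $M=\Gamma^{1}/\Gamma^{2}$. Truncating the reduced chain complex therefore
gives a functorial pointed map from the cofiber to $K(M,n+1)$. This amounts
to a map
\[
k\colon V\longrightarrow K(M,n+1)
\]
together with a lift of $u$ to the fiber $V'$ of $k$. The fiber of $W\to V'$
is the fiber of the induced map $\Phi\to K(M,n)$. It is $(n-1)$-connected,
and its $n$-th homotopy group is $\Gamma^{2}$. After finitely many
repetitions the fiber becomes $n$-connected.

When $W$ and $V$ have finite type, the construction commutes with completion.
Indeed, the fiber of $\wh{W}\to\wh{V}$ is $\wh{\Phi}$, and the lower central
series of the completed action is the completion of the original series. So
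the construction for $\wh{W}\to\wh{V}$ produces $\wh{M}=M\otimes\Zhat$, the
map $\wh{k}$, and the space $\wh{V'}$.

Now let $\cC$, $X$, $Y$, and $g$ be as in Theorem~\ref{descent}. Start with
$X_{0}=*$ and apply the construction repeatedly to $X\to X_{j-1}$, using
degrees $1=n_{1}\leq n_{2}\leq\cdots$. Since $\cC$ has finitely many objects,
we can take each degree finitely often, and often enough that the fibers for
both $X$ and $Y$ are $n$-connected when we pass from $n$ to $n+1$. We obtain
functors $M_{j}(X)$ from $\cC$ to finitely generated abelian groups, and
fiber sequences of diagrams
\[
X_{j}\longrightarrow X_{j-1}\xrightarrow{\ k_{j}\ }K(M_{j}(X),n_{j}+1).
\]
For each $n$ we have $P_{n}X\simeq P_{n}X_{j}$ when $j$ is large. The same
holds for $Y$.

The equivalence $g$ induces natural isomorphisms
$M_{j}(X)\otimes\Zhat\cong M_{j}(Y)\otimes\Zhat$. At each object, this is the
completion of an isomorphism $M_{j}(X)(c)\cong M_{j}(Y)(c)$, by the
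hypothesis on $g$. These isomorphisms are natural in $c$, because finitely
generated abelian groups embed in their completions. We use them to identify
both functors with a single functor $M_{j}$.

\begin{defn}
Let $\cM_{j}$ be the space of sequences $(k_{1},\dots,k_{j})$ of maps of
$\cC$-diagrams $k_{i}\colon W_{i-1}\to K(M_{i},n_{i}+1)$, where $W_{0}=*$ and
$W_{i}$ is the fiber of $k_{i}$. That is, $\cM_{0}$ is a point, and $\cM_{j}$
is the total space of the fibration over $\cM_{j-1}$ whose fiber at a given
sequence is
\[
\Map_{\cC}\bigl(W_{j-1},K(M_{j},n_{j}+1)\bigr).
\]
Define $\cM'_{j}$ in the same way, using $\wh{M}_{i}$ in place of $M_{i}$.
\end{defn}

The values of each $W_{i}$ are connected, nilpotent, and of finite type.
Completion preserves the fiber sequences that define them, so it induces maps
$\cM_{j}\to\cM'_{j}$.

\begin{thm}\label{moduli}
For every $j$, the map $\pi_{0}\cM_{j}\to\pi_{0}\cM'_{j}$ is injective.
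\end{thm}

This implies Theorem~\ref{descent}. The towers of $X$ and $Y$ are points of
$\cM_{j}$, and their images in $\cM'_{j}$ are the towers of $\wh{X}$ and
$\wh{Y}$. The equivalence $g$ induces the identity on each $\wh{M}_{i}$, so
by functoriality it gives a path between these images. Theorem~\ref{moduli}
then gives a path in $\cM_{j}$, and hence an equivalence $X_{j}\simeq Y_{j}$
of diagrams.

\section{The Proof of Theorem~\ref{moduli}}\label{secmoduli}

The induction on $j$ needs a stronger statement. Call a map $E\to E'$ a
\emph{componentwise completion} if it is injective on $\pi_{0}$, and each
component of $E$ is nilpotent of finite type and maps to the corresponding
component of $E'$ by a completion. We show that $\cM_{j}\to\cM'_{j}$ has this
property. We begin with a lemma on orbits.

\begin{lem}\label{orbits}
Let a finitely generated nilpotent group $U$ act nilpotently on a finitely
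generated abelian group $L$, and let $\wh{U}$ act on $\wh{L}$ by continuity.
For $k\in L$, we have $L\cap\wh{U}k=Uk$, and the stabilizer of $k$ in
$\wh{U}$ is the completion of its stabilizer in $U$.
\end{lem}

\begin{proof}
We use induction on the length of a filtration of $L$ with trivial action on
the quotients. Let $L_{0}$ be its smallest nonzero term, and let $V\subset U$
be the stabilizer of the class of $k$ in $L/L_{0}$. By induction, the
stabilizer of this class in $\wh{U}$ is $\wh{V}$. The formula $d(v)=vk-k$
defines a homomorphism $d\colon V\to L_{0}$, and by continuity the same
formula gives $\wh{d}\colon\wh{V}\to\wh{L}_{0}$. The stabilizers of $k$ are
the kernels of $d$ and $\wh{d}$, so the second assertion follows from
exactness of completion.

Now suppose that $uk\in L$ for some $u\in\wh{U}$. By induction we can
multiply $u$ on the left by an element of $U$ to arrange that $u\in\wh{V}$.
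Then $uk-k$ lies in $L_{0}\cap\wh{d}(\wh{V})$. This intersection is $d(V)$,
since $L_{0}/d(V)$ embeds in its completion. Hence $uk\in Vk$.
\end{proof}

\begin{lem}\label{fibration}
Let $D$ be a connected nilpotent space of finite type. Let $\cK$ and $\cK'$
be local systems of connective spectra on $D$ and $\wh{D}$. Suppose that the
groups $\pi_{i}\cK$ are finitely generated, with nilpotent action of
$\pi_{1}D$, and that a map $\cK\to\cK'|_{D}$ is completion on homotopy
groups. Then the induced map $E\to E'$ between the total spaces of
$\Omega^{\infty}\cK$ and $\Omega^{\infty}\cK'$ is a componentwise completion.
\end{lem}

\begin{proof}
Put $U=\pi_{1}D$, so that $\pi_{1}\wh{D}=\wh{U}$. The action of $\wh{U}$ on
$\pi_{i}\cK'$ is continuous, since it preserves the subgroups
$m\pi_{i}\cK'$ and every subgroup of finite index in $\wh{U}$ is open. It is
therefore the completion of the action of $U$ on $\pi_{i}\cK$, and in
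particular it is nilpotent. The map $\pi_{0}E\to\pi_{0}E'$ is the map of
orbit sets $(\pi_{0}\cK)/U\to(\pi_{0}\cK')/\wh{U}$, which is injective by
Lemma~\ref{orbits}.

Fix $k\in\pi_{0}\cK$, and let $E_{k}$ and $E'_{k}$ be the corresponding
components. They fiber over the covering spaces of $D$ and $\wh{D}$ given by
the stabilizers of $k$, and the fibers are the components of $k$ in
$\Omega^{\infty}\cK$ and $\Omega^{\infty}\cK'$. The map of bases is a
completion by Lemma~\ref{orbits}, and the map of fibers is a completion by
hypothesis. The fibers are simple spaces, and translation identifies their
homotopy groups with those of $\cK$ and $\cK'$ in positive degrees,
compatibly with the monodromy. So both fibrations are nilpotent, and $E_{k}$
is nilpotent of finite type. Completion preserves both fibrations. Comparing
bases and fibers, we see that $E'_{k}\to\wh{E'_{k}}$ and
$\wh{E_{k}}\to\wh{E'_{k}}$ are equivalences.
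\end{proof}

For a $\cC$-diagram of spaces $W$ and a functor $M$ from $\cC$ to abelian
groups, let $C^{*}_{\cC}(W;M)$ be the spectrum of maps of diagrams from
$\Sigma^{\infty}_{+}W$ to the Eilenberg--Mac\,Lane spectra of $M$. Write
$H^{*}_{\cC}(W;M)$ for its cohomology.

\begin{lem}\label{cohomology}
Let $W=W_{j}$ be the last stage of a tower in $\cM_{j}$, and let $M$ have
finitely generated values. Then each $H^{m}_{\cC}(W;M)$ is finitely
generated, the fundamental group of $\cM_{j}$ at this tower acts nilpotently
on it, and the maps
\[
H^{m}_{\cC}(W;M)\otimes\Zhat\longrightarrow H^{m}_{\cC}(W;\wh{M})
\longleftarrow H^{m}_{\cC}(\wh{W};\wh{M})
\]
are isomorphisms.
\end{lem}

\begin{proof}
The bar resolution of $W$ gives a natural first quadrant spectral sequence
converging to $H^{*}_{\cC}(W;M)$, with
\[
E_{1}^{s,t}=\prod_{c_{0},\dots,c_{s}}
H^{t}\bigl(W(c_{0})\times\cC(c_{0},c_{1})\times\dots\times
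\cC(c_{s-1},c_{s});M(c_{s})\bigr).
\]
It suffices to check the three assertions on these groups. The product is
finite and the spaces have finite type. This gives finite generation and the
first isomorphism. The second holds because $W(c_{0})\to\wh{W}(c_{0})$ is a
mod $p$ homology isomorphism for every $p$, and so a cohomology isomorphism
with coefficients in $\wh{M}(c_{s})$.

A loop in $\cM_{j}$ gives compatible automorphisms of the principal
fibrations $W_{i}(c)\to W_{i-1}(c)$ that induce the identity on the
cohomology of their fibers. By induction on $i$ and the Serre spectral
sequence, the fundamental group acts nilpotently on each $H^{t}(W_{i}(c);N)$,
for every finitely generated abelian group $N$. By the K\"unneth theorem it
acts nilpotently on $E_{1}^{s,t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{moduli}]
Suppose that $\cM_{j-1}\to\cM'_{j-1}$ is a componentwise completion; this is
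clear for $j=1$. Let $D$ be a component of $\cM_{j-1}$, so that $\wh{D}$ is
the corresponding component of $\cM'_{j-1}$. The part of $\cM_{j}$ over $D$
is the total space of $\Omega^{\infty}\cK$, where $\cK$ sends a tower to the
connective cover of
\[
\Sigma^{n_{j}+1}C^{*}_{\cC}(W_{j-1};M_{j}).
\]
The part of $\cM'_{j}$ over $\wh{D}$ has the same description, with
coefficients in $\wh{M}_{j}$. The map between them is induced by
\[
C^{*}_{\cC}(W_{j-1};M_{j})\longrightarrow C^{*}_{\cC}(W_{j-1};\wh{M}_{j})
\xleftarrow{\ \simeq\ }C^{*}_{\cC}(\wh{W}_{j-1};\wh{M}_{j}).
\]
By Lemmas~\ref{cohomology} and~\ref{fibration}, it is a componentwise
completion. Distinct components of $\cM_{j-1}$ map to distinct components of
$\cM'_{j-1}$, so $\cM_{j}\to\cM'_{j}$ is a componentwise completion as well.
\end{proof}

\section{The Proof of Theorem~\ref{thmB} and Two Examples}\label{secexamples}

A $G$-space whose underlying space is contractible is Borel equivalent to a
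point. We use such spaces to show that our hypotheses are needed.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $T$ be a maximal torus of $G$. Then $w=\chi(G/T)$ is positive, and
$(G/T)^{G}$ is empty because $T\neq G$. The equivariant Euler characteristic
of $G/T$ is represented by a based $G$-map $e\colon S^{V}\to S^{V}$, for some
representation $V$, whose degree on $H$-fixed points is $\chi((G/T)^{H})$ for
every closed subgroup $H$ \cite[II.8]{tD}. Enlarge $V$ so that
$\dim V^{G}\geq2$, and form the $G$-map $(1+w)\cdot\mathrm{id}-e$. Its degree
is $1$ on $S^{V}$ and $1+w$ on the $G$-fixed sphere. Its mapping cone has the
$G$-homotopy type of a finite $G$-complex and is contractible. The fixed set
of the cone is a simply connected Moore space for $\Z/(1+w)$.
\end{proof}

\begin{example}
Let $A$ be a finite acyclic complex with nontrivial fundamental group, and
let the circle $T$ act trivially on $A$. The join $A*T$ is a semifree finite
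$T$-complex with fixed set $A$. Its underlying space is the double suspension
of $A$, which is contractible. So nilpotence of the fixed set cannot be
omitted from Theorem~\ref{thmA} or from the Main Theorem.
\end{example}

\begin{example}
Let $T$ be the circle, and let $Q$ be the double mapping cylinder of
$T/C_{2}\leftarrow T\to T/C_{3}$. The evident map $Q\to T/C_{6}$ is a homology
isomorphism and is surjective on fundamental groups. Its unreduced mapping
cone $X$ is therefore contractible, and $X^{T}$ is the cone point. But
$X^{C_{6}}$ is the disjoint union of a point and a circle, so $X$ is not
$T$-homotopy equivalent to a point. So the Main Theorem fails for
disconnected stabilizers.
\end{example}

\begin{thebibliography}{99}

\bibitem{Bousfield} A. K. Bousfield, \emph{The localization of spaces with
respect to homology}, Topology \textbf{14} (1975), 133--150.

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits,
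completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{BFHM} U. Buijs, Y. F\'elix, S. Huerta, and A. Murillo, \emph{The
homotopy fixed point set of Lie group actions on elliptic spaces}, Proc.
London Math. Soc. \textbf{110} (2015), 1135--1156.

\bibitem{BS} R. Burklund and V. Subramanian, \emph{Fixed points via tilting},
arXiv:2611.01985.

\bibitem{Carlsson} G. Carlsson, \emph{Equivariant stable homotopy and
Sullivan's conjecture}, Invent. Math. \textbf{103} (1991), 497--525.

\bibitem{tD} T. tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem{DDK} E. Dror, W. G. Dwyer, and D. M. Kan, \emph{An arithmetic square
for virtually nilpotent spaces}, Illinois J. Math. \textbf{21} (1977),
242--254.

\bibitem{DK} W. G. Dwyer and D. M. Kan, \emph{Singular functors and
realization functors}, Indag. Math. \textbf{46} (1984), 147--153.

\bibitem{DMN} W. G. Dwyer, H. R. Miller, and J. Neisendorfer, \emph{Fibrewise
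completion and unstable Adams spectral sequences}, Israel J. Math.
\textbf{66} (1989), 160--178.

\bibitem{DW} W. G. Dwyer and C. W. Wilkerson, \emph{Smith theory revisited},
Ann. of Math. \textbf{127} (1988), 191--198.

\bibitem{Elmendorf} A. D. Elmendorf, \emph{Systems of fixed point sets},
Trans. Amer. Math. Soc. \textbf{277} (1983), 275--284.

\bibitem{Gray} B. Gray, \emph{Spaces of the same $n$-type, for all $n$},
Topology \textbf{5} (1966), 241--243.

\bibitem{HR} P. Hilton and J. Roitberg, \emph{On principal $S^{3}$-bundles
over spheres}, Ann. of Math. \textbf{90} (1969), 91--107.

\bibitem{Hsiang} W.-Y. Hsiang, \emph{Cohomology theory of topological
transformation groups}, Springer, 1975.

\bibitem{Illman} S. Illman, \emph{The equivariant triangulation theorem for
actions of compact Lie groups}, Math. Ann. \textbf{262} (1983), 487--501.

\bibitem{IllmanRes} S. Illman, \emph{Restricting the transformation group in
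equivariant CW complexes}, Osaka J. Math. \textbf{27} (1990), 191--206.

\bibitem{Jones} L. Jones, \emph{The converse to the fixed point theorem of
P.~A.~Smith: I}, Ann. of Math. \textbf{94} (1971), 52--68.

\bibitem{Lannes} J. Lannes, \emph{Sur les espaces fonctionnels dont la source
est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math.
IH\'ES \textbf{75} (1992), 135--244.

\bibitem{Mandell} M. A. Mandell, \emph{Cochains and homotopy type}, Publ.
Math. IH\'ES \textbf{103} (2006), 213--246.

\bibitem{MP} J. P. May and K. Ponto, \emph{More concise algebraic topology},
University of Chicago Press, 2012.

\bibitem{Miller} H. R. Miller, \emph{The Sullivan conjecture on maps from
classifying spaces}, Ann. of Math. \textbf{120} (1984), 39--87.

\bibitem{Notbohm} D. Notbohm, \emph{The fixed-point conjecture for $p$-toral
groups}, in Lecture Notes in Math. 1509, Springer, 1992.

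\bibitem{Oliver} R. Oliver, \emph{Fixed-point sets of group actions on finite
acyclic complexes}, Comment. Math. Helv. \textbf{50} (1975), 155--177.

\bibitem{SuGT} D. Sullivan, \emph{Geometric topology: localization,
periodicity and Galois symmetry (the 1970 MIT notes)}, Springer, 2005.

\bibitem{SuGen} D. Sullivan, \emph{Genetics of homotopy theory and the Adams
conjecture}, Ann. of Math. \textbf{100} (1974), 1--79.

\bibitem{SuInf} D. Sullivan, \emph{Infinitesimal computations in topology},
Publ. Math. IH\'ES \textbf{47} (1977), 269--331.

\bibitem{Wilkerson} C. W. Wilkerson, \emph{Applications of minimal simplicial
groups}, Topology \textbf{15} (1976), 111--130.

\end{thebibliography}

\end{document}
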